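\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lev}{\operatorname{Lev}}

\begin{document}

\title{Homotopy groups of leaves of logarithmic foliations with arbitrary polar divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the homotopy groups of a generic leaf of a logarithmic foliation with those of the complement of the polar divisor, with no assumption on this divisor. We give an optimal bound for the range in which they agree. Up to a perfect subgroup of the fundamental group, which can be nontrivial, we determine the exact range, and we show that it drops only along finitely many rational subspaces of forms. We also prove the Lefschetz hyperplane theorem for generic leaves of all logarithmic foliations.
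\end{abstract}

\section{Introduction}

Let $X\subset\PP^N$ be a connected projective manifold of dimension $n+1\geq 2$, let $D$ be a reduced divisor, and put $U=X-D$. Let $\omega\neq0$ be a closed logarithmic 1-form with poles in $D$. Locally it is the sum of a closed holomorphic form and of terms $\lambda\,df/f$ with $\lambda\in\C$. The leaves in $U$ of the foliation defined by $\omega$ are immersed hypersurfaces, usually transcendental.

A smooth hypersurface of $\PP^{n+1}$ has three familiar properties:
\begin{itemize}
\item[(i)] it is simply connected if $n>1$;
\item[(ii)] its general hyperplane section is connected if $n>1$;
\item[(iii)] this section has the same fundamental group if $n>2$.
\end{itemize}
Cerveau \cite[Section 2.10]{Cer} asked when a generic leaf $\LL$ shares them. The group $\pi_1(\LL)$ maps to
\[
G=\Big\{\gamma\in\pi_1(U)\ \Big|\ \int_\gamma\omega=0\Big\}.
\]
We say that $\LL$ has property $(P_1)$ if this map is onto. For $m\geq2$, it has property $(P_m)$ if this map is bijective and $\pi_l(\LL)\to\pi_l(U)$ is bijective for $1<l<m$ and onto for $l=m$.

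Adapting a method of Simpson \cite{Sim}, Rodr\'iguez-Guzm\'an \cite{RG} proved $(P_n)$ when $D$ is the polar divisor, is ample, and has simple normal crossings. He deduced (ii) and (iii) for such foliations on $\PP^{n+1}$. For general $D$, the Lefschetz theorems for leaves that we know of concern degree one: see \cite[Theorem 5.11]{CS}, Rogov \cite{Rog}, and Liu \cite{Liu}, who treats real characters and points out a gap in \cite{Rog}.

We assume nothing about $D$. Fix a resolution $\mu:\bar X\to X$, isomorphic over $U$, such that $E=\mu^{-1}(D)$ has simple normal crossings. Let $Z\subset\bar X$ be the zero set of $\omega$ as a section of $\Omega^1_{\bar X}(\log E)$, and put
\[
s=\dim\mu(Z),
\]
with $s=-\infty$ if $Z$ is empty. The word \emph{generic} excludes countably many leaves (Definition \ref{def:generic}).

\begin{THM}\label{thm:1}
Every generic leaf has property $(P_m)$ for $1\leq m\leq n-s$. For every $n$ and every $0\leq s\leq n$, this bound is optimal among foliations on $\PP^{n+1}$.
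\end{THM}

The hypotheses of \cite{RG} force $s\leq0$. For an individual form the bound need not be exact, and our second result gives the exact range. Call $\omega$ \emph{normalized} if none of its residues along $E$ is a nonzero real number. This is achieved by multiplying $\omega$ by a constant, which does not change the leaves. Let $\xi:\pi_1(U)\to\R$ be the class of $\re\omega$. The Novikov--Sikorav ring $\Lambda_\xi$ consists of the formal sums $\sum n_\gamma\gamma$, with $n_\gamma\in\Z$ and $\gamma\in\pi_1(U)$, having only finitely many terms in $\{\xi\geq x\}$ for each $x\in\R$. Consider the condition
\[
(N_m)\qquad H_k(U;\Lambda_\xi)=0\quad\text{for all }k\leq m.
\]
It involves only the homotopy type of $U$ and the class $\xi$.

\begin{THM}\label{thm:2}
Let $\omega$ be normalized and let $\LL$ be a generic leaf.
\begin{itemize}
\item[a)] Property $(P_1)$ is equivalent to $(N_1)$.
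\item[b)] For $m\geq2$, property $(P_m)$ holds if and only if $(N_m)$ holds and $\pi_1(\LL)\to G$ is injective. The kernel of this map is perfect if $(N_2)$ holds, and trivial if $s\leq n-2$.
\item[c)] For each $m\geq 1$ there are finitely many subgroups $A_\nu\subset H_1(U,\Z)$, independent of $\omega$, such that $(N_m)$ fails if and only if all periods of $\omega$ on one of the $A_\nu$ vanish.
\end{itemize}
\end{THM}

Injectivity cannot be omitted from b), even on $\PP^4$ (Example \ref{ex:braid}). On $\PP^{n+1}$, the conditions in c) are finitely many systems of integer linear relations among the residues. Part c) also shows that all homological Bieri--Neumann--Strebel--Renz (BNSR) invariants of a smooth quasi-projective variety are complements of finitely many rational subspaces (Corollary \ref{cor:bnsr}). In degree one this is due to Delzant \cite{Del} in the compact case, and is found in \cite{Rog,Liu} in general.

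Properties (ii) and (iii) need no condition at all. Call a hyperplane $H$ \emph{transverse} if $\mu^*H$ is smooth and $E+\mu^*H$ is a reduced simple normal crossing divisor. By Bertini's theorem, a general hyperplane is transverse.

\begin{THM}\label{thm:3}
Let $H$ be transverse. For all but countably many leaves $\LL$, the map $\pi_l(\LL\cap H)\to\pi_l(\LL)$ is bijective for $l<n-1$ and onto for $l=n-1$.
\end{THM}

With $H$ replaced by a neighborhood, we prove this for every leaf of every holomorphic foliation, in any codimension (Theorem \ref{thm:tube}). We do not know whether the neighborhood can be removed in that generality.

The division of a covering of $U$ into tubes around the zeros and a trivial remainder comes from \cite{Sim,RG}. Its link with the BNS invariant is Delzant's idea. In higher degrees, isolated zeros were used to prove vanishing of Novikov homology or membership in BNSR invariants in \cite{KP,LP}. Twisted cohomology is compared with vanishing cycles in \cite{KS}, and linearity statements for local systems of finite rank appear in \cite{CKSW}. For polynomials and pencils, bounds like that of Theorem \ref{thm:1} are proved in \cite{Tib,LT}. Our Morse functions are modifications of Bott's \cite{Bott}.

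\section{Generic leaves and their homotopy groups}

Let $p:Y\to U$ be the universal covering, and let $g:Y\to\C$ be a primitive of $p^*\omega$. Let $B\subset\C$ be the set of limits of $g$ along paths whose projections converge to a point of $Z$. We will see in Section \ref{sec:LS} that $B$ is a finite union of cosets of the group of periods, so it is countable. The group $G$ acts on each fiber $g^{-1}(c)$, and the quotient injects into $U$.

\begin{definition}\label{def:generic}
A \emph{generic leaf} is a connected component of $g^{-1}(c)/G$ with $c\notin B$.
\end{definition}

If $\omega$ has a pole on every component of $E$, then $B$ is the set of critical values of $g$, and this is the definition of \cite{RG}. Theorems \ref{thm:1} and \ref{thm:2} will follow from the next statement, whose proof occupies Section \ref{sec:LS}.

\begin{theorem}\label{thm:LS}
Let $c\notin B$. The fiber $F=g^{-1}(c)$ is nonempty, and the following hold.
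\begin{itemize}
\item[a)] The pair $(Y,F)$ is $m$-connected for all $m\leq n-s$.
\item[b)] If $\omega$ is normalized then, for each $k$, $H_k(Y,F)=0$ if and only if $H_k(U;\Lambda_\xi)=0$.
\item[c)] If some component of $F/G$ has property $(P_1)$, then $F$ is connected.
\item[d)] For each $m$ there are finitely many subgroups $A_\nu\subset H_1(U,\Z)$, independent of $\omega$, such that $H_k(Y,F)\neq0$ for some $k\leq m$ if and only if $\omega$ has zero periods on some $A_\nu$. A form with purely imaginary residues has zero periods on $A_\nu$ as soon as its real part does.
\end{itemize}
\end{theorem}

\begin{proof}[{\bf Proof of Theorems \ref{thm:1} and \ref{thm:2}}]
Let $\LL$ be a component of $F/G$. If $F$ is connected, it is a Galois covering of $\LL$ with group $G$, so there is an exact sequence
\[
1\to\pi_1(F)\to\pi_1(\LL)\to G\to1.
\]
Together with Theorem \ref{thm:LS} c), this shows that $(P_1)$ is equivalent to the connectedness of $F$, that is, to $H_1(Y,F)=0$. Coverings preserve higher homotopy groups. Hence $(P_m)$ is equivalent to the $m$-connectedness of $(Y,F)$, and Theorem \ref{thm:LS} a) gives Theorem \ref{thm:1}. Optimality is shown in Example \ref{ex:sharp}.

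For $m\geq2$, the Hurewicz theorem says that $(Y,F)$ is $m$-connected if and only if $F$ is simply connected and $H_k(Y,F)=0$ for $k\leq m$. Moreover $H_2(Y,F)=0$ implies $H_1(F)=0$, so that $\pi_1(F)$ is perfect. Theorem \ref{thm:2} now follows from Theorem \ref{thm:LS} b), d) and Theorem \ref{thm:1}.
\end{proof}

\begin{corollary}\label{cor:ample}
\begin{itemize}
\item[a)] If $U$ contains no complete curve and $\omega$ has nonzero residue on every component of $E$, then generic leaves have property $(P_n)$.
\item[b)] Suppose that $D$ is the polar divisor, is ample, and has simple normal crossings outside a closed algebraic set of dimension $w$, where $-1\leq w\leq n-2$. Then generic leaves have property $(P_{n-w-1})$.
\end{itemize}
\end{corollary}

\begin{proof}
The set $Z$ misses the components of $E$ with nonzero residue. In a), it is therefore a compact subvariety of $U$, hence finite. In b), take $\mu$ isomorphic outside the given set. Then $\dim(\mu(Z)\cap D)\leq w$, so $s\leq w+1$ by ampleness.
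\end{proof}

Up to a sign convention, the BNSR invariant $\Sigma^m(U;\Z)$ is the set of nonzero $\xi\in H^1(U,\R)$ that satisfy $(N_m)$. It is an open set; see \cite{FGS} for both facts.

\begin{corollary}\label{cor:bnsr}
For every smooth connected quasi-projective variety $U$ and every $m\geq1$, the complement of $\Sigma^m(U;\Z)$ in $H^1(U,\R)$ is a finite union of rational linear subspaces. In particular $\Sigma^m(U;\Z)=-\Sigma^m(U;\Z)$.
\end{corollary}

\begin{proof}
We may assume $\dim U\geq2$, after multiplying $U$ by $\C$. Write $U=X-D$ with $D$ a simple normal crossing divisor. By Hodge theory, each $\xi\neq0$ is the class of $\re\omega$ for a logarithmic form with purely imaginary residues. Such a form is normalized. By Theorem \ref{thm:LS} b) and d), $(N_m)$ fails exactly when $\xi$ vanishes on some $A_\nu$.
\end{proof}

\begin{example}\label{ex:sharp}
Fix $0\leq s\leq n$. Let $U'$ be the complement of $n+3-s$ hyperplanes in general position in $\PP^{n+1-s}$, so that $\chi(U')=\pm1$. Let $\omega'$ be a normalized form with poles on all these hyperplanes, and let $\omega$ be its pullback by a linear projection from $\PP^{n+1}$. Then $U\cong U'\times\C^s$ has the homotopy type of a finite complex of dimension $n+1-s$.

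If $(N_{n+1-s})$ held, the Novikov complex of $U$ would be acyclic, hence contractible. Extending scalars to a field of Novikov series would give $\chi(U)=0$, which is false. So $(P_{n+1-s})$ fails, and $Z\neq\emptyset$. Let $\mu$ be the blow-up of the center of the projection. Then $Z$ is the union of the fibers $\PP^s$ over the finitely many zeros of $\omega'$, and $\dim\mu(Z)=s$. Thus Theorem \ref{thm:1} is optimal. So is Corollary \ref{cor:ample} b), since here $w=s-1$.
\end{example}

\begin{example}\label{ex:braid}
Let $\Delta:\C^4\to\C$ be the discriminant of $t^5+a_2t^3+a_3t^2+a_4t+a_5$. Consider on $\PP^4$ the form $\omega=\sqrt{-1}\,d\Delta/(\Delta-1)$, with $U=\C^4-\{\Delta=1\}$. Since $\Delta$ is weighted homogeneous, it is a fibration over $\C^*$, and the preimages of discs centered at $0$ are contractible. Its fiber $F$ is connected, and $\pi_1(F)$ is the commutator subgroup of the braid group on five strands. This group is nontrivial and perfect \cite{GL}.

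The covering $\{(a,w)\mid\Delta(a)=1+e^w\}$ of $U$ is obtained from $F$, up to homotopy, by attaching one cone over $F$ for each solution of $e^w=-1$. It is therefore simply connected, and equals $Y$. We get $G=1$ and $H_k(Y,F)=\bigoplus\tilde H_{k-1}(F)=0$ for $k\leq2$. Hence $(N_2)$ holds, although the generic leaf $F$ is not simply connected.
\end{example}

\section{A Lefschetz--Simpson theorem for arbitrary divisors}\label{sec:LS}

Let $\Theta=T\bar X(-\log E)$. A \emph{logarithmic field} is a $C^\infty$ section of $\Theta$, regarded as a real vector field. Its flow preserves the strata of $E$. A Hermitian metric on $\Theta$ induces a complete metric on $U$.

We write $\Lev$ for the Levi form and $\kappa=\Lev\log\sum|z_l|^2$ for the Fubini--Study form. Put $\psi=-\log\|\sigma\|^2$, where $\sigma$ is a section defining $D$ and $\|\sigma\|\leq1$. This function is nonnegative and proper on $U$. Its differential extends to a smooth linear form on $\Theta$, and $\Lev\psi\leq C\kappa$ for some constant $C$.

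\subsection*{Tubes around the zeros}

Let $Z_i$ be the connected components of $Z$. Residues are constant, so $\omega$ has no residue on the components of $E$ that meet $Z$. It is thus holomorphic near $Z$. There, $Z$ is the set of points at which $\omega$ vanishes on the stratum through the point. Local primitives are therefore locally constant on $Z$. Those that vanish on $Z_i$ glue to a primitive $g_i$ near $Z_i$.

By Sard's theorem, $Z_i$ has arbitrarily small compact connected neighborhoods $M_i=\{r_i\leq1\}$ whose smooth boundary is transverse to the intersections of $\{g_i=0\}$ with the strata. These intersections are smooth away from $Z_i$. We take the $M_i$ disjoint. By compactness there is a square $Q=\{|\re w|\leq\varepsilon,\ |\im w|\leq\varepsilon\}$ such that
\begin{equation}\label{eq:trans}
(\omega,dr_i):\Theta\to\C\times\R\quad\text{is onto along }T_i=\partial M_i\cap g_i^{-1}(Q).
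\end{equation}
We call $N_i=M_i\cap g_i^{-1}(Q)$ a \emph{tube}, and put $N_i^*=N_i-E$. A partition of unity gives logarithmic fields $v_1,v_2$ on $\bar X-Z$ with
\[
\omega(v_1)=1,\qquad\omega(v_2)=\sqrt{-1},\qquad v_1(r_i)=v_2(r_i)=0\ \text{ near }T_i.
\]
Their flows show that $g_i:N_i^*\to Q$ is a locally trivial fibration over $Q-\{0\}$. Let $F_i$ be a fiber of this fibration. The homotopy type of $(N_i^*,F_i)$ does not depend on the fiber. It is unchanged if $Q$ is replaced by a smaller rectangle around $0$ and $F_i$ by the preimage of a side. Put
\[
\Phi_k(N_i)=H_k\big(p^{-1}N_i^*,\,p^{-1}F_i\big).
\]
The set $p^{-1}N_i^*$ is the disjoint union of the pieces $N_{i,a}$ on which $g=g_i\circ p+a$. As $M_i-E$ is connected, $\pi_1(U)$ permutes these pieces transitively, and $a$ runs over one coset of the group of periods. The union of these cosets is $B$.

\subsection*{Trivialization outside the tubes}

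Lift $v_1,v_2$ to $Y$ and consider a trajectory of a constant linear combination of them. If it ceases to exist in finite time, its projection eventually leaves every compact subset of $\bar X-Z$. The trajectory then ends inside some $N_{i,a}$, with $g$ tending to $a$. Consequently $g$ is $G$-equivariantly trivial over every segment or line contained in $\C-B$.

Any two points of $\C-B$ are joined by a broken line in $\C-B$, since $B$ is countable. So the fibers over these points are all isotopic, and they are nonempty because $g$ is open.

Put $h=\re g$, and write $Y_x$, $Y_{[x,x']}$, $Y_{\leq x}$, $Y_{\geq x}$ for the corresponding preimages under $h$. Call $x\in\R$ \emph{regular} if $x\notin\re B$. For regular $x$, the pair $(Y,Y_x)$ is homotopy equivalent to $(Y,F)$.

\begin{lemma}\label{lem:slab}
Let $x<x'$ be regular.
\begin{itemize}
\item[a)] The inclusion $Y_{x'}\to Y_{[x,x']}$ is homotopic to a map into $Y_x$.
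\item[b)] If $x'-x<\varepsilon$, then $Y_{[x,x']}$ deformation retracts onto the union of $Y_x$ and the disjoint sets $N_{i,a}\cap Y_{[x,x']}$ with $x<\re a<x'$.
\end{itemize}
The same holds with the roles of $Y_x$ and $Y_{x'}$ exchanged.
\end{lemma}

\begin{proof}
For a), choose $y\notin\im B$. Retract $Y_{x'}$ vertically onto the fiber over $x'+\sqrt{-1}\,y$, and move this fiber horizontally.

For b), let $R$ be the closure of the complement of the listed sets in $Y_{[x,x']}$. Its frontier $R'$ lies over the $T_i$ and over the horizontal sides of the squares, so $v_1$ is tangent to it. A trajectory in $R$ cannot approach $Z$, because it would then enter the interior of a listed set. The flow thus identifies $(R,R')$ with $(R\cap Y_x,R'\cap Y_x)\times[x,x']$. Since $R'\cap Y_x$ is collared in $R\cap Y_x$, the set $R$ deformation retracts onto $(R\cap Y_x)\cup R'$.
\end{proof}

\begin{proposition}\label{prop:glue}
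\begin{itemize}
\item[a)] If all pairs $(N_i^*,F_i)$ are $m$-connected, so is $(Y,F)$.
\item[b)] $H_k(Y,F)=0$ if and only if $\Phi_k(N_i)=0$ for all $i$.
\item[c)] Suppose $\xi\neq0$ and let $x$ be regular. The conditions in b) are equivalent to $H_k(Y,Y_{\leq x})=0$. For regular $x'>x$, the map $H_k(Y,Y_{\leq x})\to H_k(Y,Y_{\leq x'})$ is onto.
\end{itemize}
\end{proposition}

\begin{proof}
Cut $Y$ into thin slabs on both sides of $Y_x$. By Lemma \ref{lem:slab} b), each slab attaches a disjoint union of pairs that are, up to homotopy, coverings of the $(N_i^*,F_i)$. A compact set meets finitely many slabs, and a) follows.

Let $x<x'<x''$ be regular, allowing $x''=\infty$. By excision, the connecting map of the triple $(Y_{[x,x'']},Y_{[x,x']},Y_x)$ factors through $H_{*}(Y_{x'})\to H_{*}(Y_{[x,x']},Y_x)$. This map is zero by Lemma \ref{lem:slab} a). We obtain exact sequences
\[
0\to H_k(Y_{[x,x']},Y_x)\to H_k(Y_{[x,x'']},Y_x)\to H_k(Y_{[x',x'']},Y_{x'})\to0.
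\]
For $x''=\infty$ they give the surjectivity in c), since $H_k(Y,Y_{\leq x})=H_k(Y_{\geq x},Y_x)$.

They also give $H_k(Y_{\geq x},Y_x)$ an exhaustive increasing filtration. Its graded group is the direct sum of the groups $H_k(N_{i,a},N_{i,a}\cap p^{-1}F_i)$ with $\re a>x$. Each of these vanishes if and only if the corresponding $\Phi_k(N_i)$ does. If $\xi\neq0$, every index $i$ occurs, which proves c). The other side of $Y_x$ is treated in the same way, and
\[
H_k(Y,Y_x)=H_k(Y_{\geq x},Y_x)\oplus H_k(Y_{\leq x},Y_x)
\]
gives b).
\end{proof}

\subsection*{Morse theory with a barrier}

In the next lemma the function $\beta$ keeps the deformation away from infinity. It does not appear in the final sublevel set.

\begin{lemma}\label{lem:morse}
Let $W$ be a smooth manifold, possibly with boundary. Let $u:W\to[-\infty,\infty)$ be continuous, and smooth where it is finite. Let $\beta\geq0$ be smooth, and let $a<b$. Suppose that $K=\{u\geq a,\ u+\beta\leq b\}$ is compact and that, for all $t\in[0,1]$:
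\begin{itemize}
\item[(1)] the restriction of $u+t\beta$ to $\partial W$ has no critical point in $K$;
\item[(2)] at each critical point of $u+t\beta$ in $K$, the Hessian has at least $q$ negative eigenvalues.
\end{itemize}
Let $k<q$ and $a'>a$. Then every map $(D^k,S^{k-1})\to(\{u+\beta<b\},\{u<a\})$ is homotopic in $W$, relative to $S^{k-1}$, to a map into $\{u<a'\}$.
\end{lemma}

\begin{proof}
Increase $a$ and decrease $b$ slightly, so that $a$, $b$ and $(a,b)$ are regular values of $u$, $u+\beta$ and $(u,u+\beta)$ respectively, on $W$ and on $\partial W$. On the open set $\{\beta<b-a\}$ define
\[
f=\frac{u-a}{b-a-\beta}.
\]
The set $\{u+\beta<b\}\cup\{u<a\}$ is the union of the open sets $\{f<1\}$ and $\{u<a\}$, which meet in $\{f<0\}$. It suffices to show that $\{f<1\}$ is obtained from $\{f<0\}$, up to homotopy, by attaching cells of dimension at least $q$.

Where $f=t$, the differential $df$ is a positive multiple of $d(u+t\beta)$. At a critical point the same is true of the Hessians. The slab $\{0\leq f\leq1\}$ is $K$ minus the compact corner $\{u=a,\ \beta=b-a\}$. Near this corner, $(u,\beta)$ is a submersion on $W$ and on $\partial W$. So there is a vector field near the corner, tangent to $\partial W$, which fixes $\beta$ and increases $u$, hence $f$.

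The critical set of $f$ in the slab is therefore compact, and it avoids $\partial W$ and the levels $0,1$. A $C^2$-small perturbation near it makes $f$ a Morse function with all indices at least $q$. By (1), our vector field extends to a gradient-like field tangent to $\partial W$. It fixes $\beta$ near the corner, so no trajectory approaches the corner. Ordinary Morse theory now applies to the slab.
\end{proof}

Recall that on a complex manifold, (2) holds whenever $\Lev(u+t\beta)$ is negative definite on a complex subspace of dimension $q$.

\subsection*{The proof of Theorem \ref{thm:LS}}

\begin{proof}[Proof of a)]
By Proposition \ref{prop:glue} a), we must show that each $(N_i^*,F_i)$ is $(n-s)$-connected. Choose coordinates such that $z_0,\dots,z_s$ have no common zero on $\mu(Z)$. Take the tubes small enough for
\[
\varphi=\log\sum_{l=0}^N|z_l|^2-\log\sum_{l=0}^s|z_l|^2
\]
to be smooth on them. On the kernel of the differential of $(z_0:\dots:z_s)$ we have $\Lev\varphi=\kappa$. This kernel has dimension at least $n+1-s$.

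Let $F_i$ be the fiber over $c_0=\varepsilon/4$. For small $\eta>0$ put
\[
u=\log|g_i-c_0|^2-\eta\varphi,\qquad W=\{x\in N_i^*\mid u(x)<2\log(\varepsilon/2)\}.
\]
The set $W$ contains the part of $N_i^*$ over the disc $|w-c_0|\leq\varepsilon/3$, which has $0$ in its interior. It is contained in the part over $|w-c_0|\leq2\varepsilon/3$. So $\partial W\subset T_i$, and any map $(D^k,S^{k-1})\to(N_i^*,F_i)$ can be deformed into $W$ relative to its boundary.

Fix such a map into $W$, with $k\leq n-s$. Choose $b<2\log(\varepsilon/2)$ with $u<b$ on its image. Put $\beta=\eta'\psi$, where $\eta'>0$ is so much smaller than $\eta$ that $C\eta'<\eta$ and $u+\beta<b$ on the image. For every $a<b$, the set $K$ of Lemma \ref{lem:morse} is compact.

On the kernel above, $\Lev(u+t\beta)\leq(-\eta+C\eta')\kappa<0$. This gives (2) with $q=n+1-s$. The logarithmic field
\[
\tfrac12\big(\re(g_i-c_0)\,v_1+\im(g_i-c_0)\,v_2\big)
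\]
is tangent to $T_i$. Along $T_i$, the derivative of $u+t\beta$ in its direction is $1+O(\eta+\eta')>0$. This gives (1).

Taking $a$ very negative, we deform the map into the preimage of the disc $|w-c_0|<\varepsilon/4$. Since $g_i$ is trivial over that disc, we can deform it further into $F_i$.
\end{proof}

For b) and c) we need to compare $Y$ with a cocompact subset.

\begin{lemma}\label{lem:core}
If $\omega$ is normalized, then $\xi\neq0$. Moreover, $U$ deformation retracts onto a compact manifold with boundary $U_c$, in such a way that the lifted deformation of $Y$ changes $h$ by a bounded amount.
\end{lemma}

\begin{proof}
A nonreal residue gives a period with nonzero real part. If there are no residues, $\omega$ is holomorphic on $\bar X$, and $\xi\neq0$ by the maximum principle.

We construct near $E$ a vector field $v$ on $U$ such that
\[
v(\psi)\leq-1,\qquad|\re\omega(v)|\leq C'e^{-\tau\psi}
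\]
for some $C',\tau>0$. These conditions are convex and $E$ is compact, so it is enough to work near a point of $E$. Let $E=\{y_1\cdots y_r=0\}$ there. Then $\psi+\sum m_l\log|y_l|^2$ is smooth, for some integers $m_l\geq1$.

Suppose first that some residue $\lambda_l$ is nonzero at this point. For $\alpha\in\C$, the values of $d\psi$ and $\re\omega$ on $\alpha y_l\partial_l$ at the point are $-2m_l\re\alpha$ and $\re(\lambda_l\alpha)$. Since $\lambda_l\notin\R$, the two forms are independent on $\Theta$. We can thus arrange $v(\psi)=-1$ and $\re\omega(v)=0$.

Otherwise $\omega$ is holomorphic near the point, and we take
\[
v=\Big(\sum_l|y_l|^{-2}\Big)^{-1}\sum_l|y_l|^{-2}\,y_l\partial_l.
\]
Near the point we have $v(\psi)\leq-1$ and $|\omega(v)|=O(\min_l|y_l|)=O(e^{-\tau\psi})$.

For $R$ large, the flow of $v$ retracts $U$ onto $U_c=\{\psi\leq R\}$. The integral of $|\re\omega(v)|$ along a trajectory is at most $C'/\tau$.
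\end{proof}

\begin{proof}[Proof of b)]
Triangulate $U_c$ and let $Y'=p^{-1}U_c$. Let $Y'_x$ be the union of the simplices of $Y'$ contained in $\{h\leq x\}$. The complex computing $H_*(U;\Lambda_\xi)$ is the inverse limit of $C_*(Y',Y'_x)$ as $x\to-\infty$ through a sequence of regular values.

The oscillation of $h$ on simplices is bounded. So, by Lemma \ref{lem:core}, inclusion and retraction identify the towers $H_*(Y',Y'_x)$ and $H_*(Y,Y_{\leq x})$ up to a bounded shift of $x$. They have the same $\varprojlim$ and $\varprojlim^1$.

The second tower has surjective maps by Proposition \ref{prop:glue} c), so its $\varprojlim^1$ vanishes. Milnor's exact sequence gives
\[
H_k(U;\Lambda_\xi)=\varprojlim H_k(Y,Y_{\leq x}).
\]
By surjectivity again, this limit is zero if and only if all its terms are zero. We conclude by Proposition \ref{prop:glue} c).
\end{proof}

\begin{proof}[Proof of c)]
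We may normalize $\omega$. Put $\hat Y=Y/G$, whose deck group is abelian, and fix a deck transformation $\gamma$ with $\xi(\gamma)>0$. There is a constant $C'$ such that every $y\in\hat Y$ is joined to $\gamma y$ by a path on which $h\geq h(y)-C'$. For points over $U_c$ this follows from compactness and commutativity. Lemma \ref{lem:core} extends it to all points.

We claim that $\hat Y_{\geq x}$ is connected for regular $x$. Given two points of this set, move them slightly and then along $v_1$ to points $y,y'$ with $h\geq x+C'$. These are joined within $\hat Y_{\geq x}$ to $\gamma^jy$ and $\gamma^jy'$ for all $j\geq0$. For large $j$, the translate by $\gamma^j$ of a fixed path from $y$ to $y'$ lies in $\hat Y_{\geq x}$. This proves the claim. Likewise $\hat Y_{\leq x}$ is connected.

Let $\LL$ be a component of $F/G$ with property $(P_1)$. Moving $c$, we may assume that $x=\re c$ is regular. Then $\hat Y_x\cong(F/G)\times\R$. If this hypersurface were disconnected, some loop in $\hat Y$ would cross the component $\LL\times\R$ exactly once. Intersection with that component would define a nonzero homomorphism $G\to\Z$ vanishing on $\pi_1(\LL)$, contrary to $(P_1)$. Hence $F/G=\LL$, and $(P_1)$ implies that $F$ is connected.
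\end{proof}

\begin{proof}[Proof of d)]
Let $V=H^0(\bar X,\Omega^1(\log E))$; all its elements are closed. Let $\mathcal B\subset V-\{0\}$ be the set of forms with $H_k(Y,F)\neq0$ for some $k\leq m$. It is invariant under $\C^*$. Every nonzero form can be normalized by an arbitrarily small rotation, and $(N_m)$ is an open condition on $\xi\neq0$. So part b) shows that $\mathcal B$ is closed in $V-\{0\}$.

\emph{The subgroups.} Given $\omega\neq0$ and a component $Z_i$ of its zero set, let $E'$ be the union of the components of $E$ that miss $Z_i$. Let $A\subset H_1(U,\Z)$ be the preimage of the image of $H_1(Z_i)$ under the surjection $H_1(U)\to H_1(\bar X-E')$. The kernel of this surjection is generated by the meridians of the other components of $E$. So the space $A^\perp\subset V$ of forms with zero periods on $A$ consists of the forms that are holomorphic and exact near $Z_i$. In particular $\omega\in A^\perp$.

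Only finitely many subgroups $A$ arise in this way. Indeed, by Hardt's theorem \cite{Har}, $V$ is a finite union of path connected semialgebraic sets over which the family of zero sets is topologically trivial, compatibly with the components of $E$. Along a path in such a set, $E'$ and the image of $H_1(Z_i)$ do not change.

Suppose that a form $\omega'$ has imaginary residues and that $\re\omega'$ has zero periods on $A$. Then $\omega'$ is holomorphic near $Z_i$, and $\re\omega'$ has a pluriharmonic primitive there. This primitive is constant on the compact connected analytic set $Z_i$. Local holomorphic primitives of $\omega'$ are then locally constant on $Z_i$, so $\omega'\in A^\perp$. This proves the last assertion of d).

\emph{Persistence.} Let $\omega\in\mathcal B$. By Proposition \ref{prop:glue} b), $\Phi_k(N_i)\neq0$ for some $i$ and some $k\leq m$. We may take the tubes so small that each $M_i$ lies in a neighborhood of $Z_i$ that misses the corresponding $E'$ and deformation retracts onto $Z_i$. Let $A$ be the subgroup attached to this $Z_i$. We claim that every $\omega'\in A^\perp$ close to $\omega$ belongs to $\mathcal B$.

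Such a form has a primitive $g'$ on $M_i$ close to $g_i$. Put $g_t=(1-t)g_i+tg'$ for $t\in[0,1]$. Condition (\ref{eq:trans}) holds for each $g_t$. The zeros of $dg_t$ on $\Theta|_{M_i}$ stay close to $Z_i$, hence in the interior of $M_i\cap g_t^{-1}(Q)$. So there is a time-dependent logarithmic field $v$ with $v(r_i)=0$ along $\partial M_i$ and $\partial_tg_t+v(g_t)=0$ near $g_t^{-1}(\partial Q)$. Its flow carries $N_i$ to $N'=M_i\cap g'^{-1}(Q)$, preserving $E$ and the fibers over $\partial Q$. Thus $\Phi_k(N')\neq0$, where this group is defined as for a tube.

Now choose tubes for $\omega'$, each either interior to $N'$ or disjoint from it. Choose the field $v_1$ of $\omega'$ tangent also to $\partial M_i$ along $N'$. The proof of Lemma \ref{lem:slab} b) then applies inside $N'-E$. It builds this space from the preimage of the left side of $Q$ by attaching, in finitely many steps, the tubes contained in $N'$. If all of them had $\Phi_k=0$, so would $N'$. By Proposition \ref{prop:glue} b), $\omega'\in\mathcal B$.

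\emph{Conclusion.} Keep $\omega$ and $A$ as above. Remove from $A^\perp$ the origin and all those subspaces $A'^\perp$ of our finite family that do not contain $A^\perp$. What remains is a connected dense open subset $O$ of $A^\perp$.

The set $\mathcal B\cap O$ is closed in $O$, and nonempty by persistence. It is also open, because the subspace $A'^\perp$ that persistence attaches to a point of $\mathcal B\cap O$ must contain $A^\perp$. Hence $O\subset\mathcal B$, and $A^\perp-\{0\}\subset\mathcal B$ since $\mathcal B$ is closed. Thus $\mathcal B$ is the union of some of the finitely many sets $A^\perp-\{0\}$.
\end{proof}

\section{Hyperplane sections of leaves}

Let $H=\{z_0=0\}$. Put $u=\log\big(|z_0|^2/\sum|z_l|^2\big)\leq 0$ and $H_\delta=\{u<2\log\delta\}$. Outside $H$ we have $\Lev u=-\kappa$. We first treat the neighborhoods $H_\delta$, and then pass to $H$.

\subsection*{Neighborhoods of a hyperplane}

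For algebraic leaves and small $\delta$, the next result is a case of \cite[Part II, Section 1.2]{GM}. A related theorem, for nonsingular foliations of compact manifolds and Donaldson-type divisors, is proved in \cite{MPP}.

\begin{theorem}\label{thm:tube}
Let $U_0\subset\PP^N$ be a smooth quasi-projective variety, and let $L$ be any leaf of a nonsingular holomorphic foliation of dimension $q$ on $U_0$. For every hyperplane $H$ and every $\delta>0$, the pair $(L,L\cap H_\delta)$ is $(q-1)$-connected.
\end{theorem}

\begin{proof}
Let $f_j$ be forms of degree $d$ that define $\overline{U_0}-U_0$. After scaling them, the function
\[
\psi_0=d\log\sum|z_l|^2-\log\sum|f_j|^2
\]
is nonnegative and proper on $U_0$, and $\Lev\psi_0\leq d\kappa$.

We also need a barrier for the ends of $L$ that stay inside $U_0$. Fix a complete metric on $U_0$, and let $\ell$ be the distance in $L$ from a base point. It is a proper function on $L$. Take a locally finite atlas of foliated charts whose plaques have diameter at most $1$, and a subordinate partition of unity with compact supports. It induces a partition of unity $(\chi_P)$ on $L$, indexed by the plaques $P\subset L$. Put
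\[
\rho=\sum_P(\inf\nolimits_P\ell)\,\chi_P\geq0.
\]
Then $|\rho-\ell|\leq1$, so $\rho$ is proper. At a point $x$ we have
\[
\Lev\rho=\sum_P\big(\inf\nolimits_P\ell-\ell(x)\big)\Lev\chi_P,
\]
and the coefficients of the nonzero terms are bounded by $1$. Hence $\Lev\rho$ is bounded on the part of $L$ lying in any compact subset of $U_0$.

Consider a map $(D^k,S^{k-1})\to(L,L\cap H_\delta)$ with $k<q$. Choose $a<2\log\delta$ with $u<a$ on the sphere, and $b>a$ with $u+\psi_0/4d<b$ on the disc. The set $K_0=\{\psi_0/4d\leq b-a\}$ is compact in $U_0$. Choose $\eta>0$ so small that $\eta\Lev\rho\leq\kappa/4$ on $L\cap K_0$, and that
\[
\beta=\psi_0/4d+\eta\rho
\]
satisfies $u+\beta<b$ on the disc. The set $K$ of Lemma \ref{lem:morse} is compact in $L$ and contained in $K_0$. On $K$ we have $\Lev(u+t\beta)\leq-\kappa/2$. The lemma, with $a'=2\log\delta$, finishes the proof.
\end{proof}

\subsection*{The proof of Theorem \ref{thm:3}}

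Let $\hat H=\mu^*H$, and let $Z_H\supset Z$ be the zero set of $\omega$ in $\Omega^1(\log(E+\hat H))$. We now use the tubes $N_i$ of Section \ref{sec:LS} for the divisor $E+\hat H$. Let $B_H$ be the countable set of values of $g-g_i\circ p$ on the sets $p^{-1}(N_i-E)$. We prove the theorem for every component $\LL$ of $g^{-1}(c)/G$ with $c\notin B_H$.

Such a leaf contains no zero of $\omega$. By Theorem \ref{thm:tube}, applied to $U-Z$, the pair $(\LL,\LL\cap H_\delta)$ is $(n-1)$-connected. It remains to show that $(\LL\cap H_\delta,\LL\cap H)$ is $(n-1)$-connected for some $\delta>0$.

We keep the notation $\Theta=T\bar X(-\log E)$. Let $x\in\hat H-Z_H$, and let $y$ be a local equation of $\hat H$. The image of $T\bar X(-\log(E+\hat H))$ in $\Theta_x$ is $\ker dy$, and $\omega$ is nonzero on it. If $x\in T_i$, then $(\omega,dr_i)$ maps it onto $\C\times\R$, by (\ref{eq:trans}). So near $x$ there are logarithmic fields $\zeta_1,\zeta_2$ with
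\[
\omega(\zeta_j)=0,\qquad\zeta_1(y)=1,\qquad\zeta_2(y)=\sqrt{-1},
\]
and which also annihilate $r_i$ if $x\in T_i$. Glue the fields $-(\re y)\zeta_1-(\im y)\zeta_2$ by a partition of unity. We obtain, on a neighborhood of $\hat H-Z_H$, a logarithmic field $\zeta$ such that
\[
\omega(\zeta)=0,\qquad\zeta(r_i)=0\text{ along }T_i,\qquad\zeta(u)\leq-1,\qquad|\zeta|=O(e^{u/2}).
\]
The last bound is uniform on compact sets. Trajectories that stay in such a set have uniformly small tails in the complete metric of $U$. They therefore converge uniformly, inside their leaves, to points of $H$.

On $\LL\cap N_i$ the function $g_i$ is locally constant, and it does not vanish because $c\notin B_H$. Let $\LL_\alpha$ be the nonempty sets $\LL\cap N_i\cap g_i^{-1}(w)$ with $w$ interior to $Q$. They form a locally finite family of disjoint submanifolds of $\LL$, of codimension zero, with boundaries in the $T_i$. The closure of each in $\bar X$ is compact and misses $Z_H$. Let $\LL'$ be the closure in $\LL$ of the complement of their union. It misses the interiors of all the tubes.

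Choose $\delta$ so small that $\zeta$ is defined at all points of $\bar X$ that satisfy $u\leq2\log\delta$ and are not interior to a tube. The flow of $\zeta$ preserves $\LL'$ and the $\partial\LL_\alpha$. It gives deformation retractions
\begin{equation}\label{eq:retr}
\LL'\cap H_\delta\longrightarrow\LL'\cap H,\qquad\partial\LL_\alpha\cap H_\delta\longrightarrow\partial\LL_\alpha\cap H.
\end{equation}
For each $\alpha$, it also retracts $\LL_\alpha\cap H_{\delta_\alpha}$ onto $\LL_\alpha\cap H$, for some $\delta_\alpha<\delta$ that depends on $\alpha$.

Let $W=\LL_\alpha\cap H_\delta$, and consider a map $(D^k,S^{k-1})\to(W,\LL_\alpha\cap H)$ with $k<n$. We apply Lemma \ref{lem:morse} with $a<a'=2\log\delta_\alpha$ and $\beta=\eta\psi$. We choose $b$ between $a$ and $2\log\delta$, and $\eta>0$ small, so that $u+\beta<b$ on the disc. The set $K$ is compact. Condition (1) holds because $\zeta(u+t\beta)\leq-1+O(\eta)$ on $\partial W$. Condition (2) holds with $q=n$ because $\Lev(u+t\beta)\leq(-1+C\eta)\kappa$. The map can thus be deformed into $H_{\delta_\alpha}$, and then into $H$. So $(\LL_\alpha\cap H_\delta,\LL_\alpha\cap H)$ is $(n-1)$-connected.

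Both $\LL\cap H_\delta$ and $\LL\cap H$ are glued from their parts in $\LL'$ and in the $\LL_\alpha$ along collared boundaries. By (\ref{eq:retr}), the inclusion of the second space in the first is a homotopy equivalence on the part in $\LL'$ and on the boundaries. It is $(n-1)$-connected on the other parts. By the gluing theorem for connectivity \cite[Theorem 6.7.9]{tD}, it is $(n-1)$-connected. This proves Theorem \ref{thm:3}. \qed

\end{document}
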